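\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\lessapprox}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\St}{\mathbb{S}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\title{Non-uniqueness of weak solutions with bounded vorticity \\ for a two-dimensional fluid-particle system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
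A rigid body in a planar perfect fluid has a unique motion, up to collision, when the vorticity is bounded. If the body shrinks to a point and keeps its mass and circulation, one obtains the Euler equation coupled with a massive point vortex. We prove that Yudovich's uniqueness theorem fails for this limit system. For any mass, any nonzero circulation and any nonzero initial velocity of the particle, there is a H\"older continuous, compactly supported initial vorticity which gives rise to a continuum of solutions, with pairwise distinct trajectories of the particle. There is no external force and no boundary.
\end{abstract}

\section{Introduction}

This paper is about a solid moving in a perfect incompressible fluid of the plane, in the limit where the solid is reduced to a point. We ask whether the initial data determine the motion when the vorticity is bounded.

\subsection{From a rigid body to a massive point vortex}

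For a fluid alone the answer is yes, by the theorem of Yudovich \cite{Yu}. It remains yes in the presence of a smooth rigid body. This was proved by Glass, Lacave and Sueur \cite{GLS} in the whole plane, and by Glass and Sueur \cite{GS} in a bounded domain, up to the first collision.

Now let the body shrink to a point $h(t)$, while its mass $m>0$ and the circulation $\gamma\neq0$ around it stay fixed. It is shown in \cite{GLS} that, along a subsequence, the solutions converge to a solution of
\begin{gather}
\label{E1} \partial_t\omega+\div\big([u+\gamma K(\cdot-h)]\,\omega\big)=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\\
\label{E2} m h''=\gamma\,\big(h'-u(t,h)\big)^\perp,\\
\label{E3} \omega|_{t=0}=\omega_0,\qquad h(0)=h_0,\qquad h'(0)=\ell_0 .
\end{gather}
Here $x^\perp=(-x_2,x_1)$, and the right hand side of \eqref{E2} is the Kutta--Joukowski lift. Several bodies in a bounded domain are treated in \cite{GS2}.

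\begin{Definition}[see \cite{LM2}]
A global weak solution is a pair $(\omega,h)$, with $h\in C^2([0,\infty))$ and $\omega\in L^\infty_{loc}([0,\infty);L^1\cap L^\infty(\R^2))$ weakly-$*$ continuous in time, which satisfies \eqref{E1} in the sense of distributions, \eqref{E2} and \eqref{E3}.
\end{Definition}

The known Cauchy theory is the following.

\begin{Theorem}[see \cite{GLS,LM2}]\label{Known}
For any compactly supported $\omega_0\in L^\infty(\R^2)$ and any $h_0,\ell_0$, there is a global weak solution. If $\omega_0$ is constant near $h_0$, then the solution is unique, and $\omega(t)$ is constant near $h(t)$.
\end{Theorem}

\subsection{Non-uniqueness}

Uniqueness without the constancy assumption was left open, see the discussions in \cite{LM2,GS2}. Our main result is that it does not hold.

\begin{Theorem}\label{Main}
Let $m>0$, $\gamma\neq0$, $h_0\in\R^2$, $\ell_0\in\R^2\setminus\{0\}$ and $T>0$. There is a H\"older continuous function $\omega_0$, smooth outside $h_0$, supported in an arbitrarily small disc centered at $h_0$ and satisfying
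\begin{equation}\label{almostLip}
|\omega_0(x)|\leq C\,|x-h_0|\,\big|\log|x-h_0|\big|^{8},
\end{equation}
such that \eqref{E1}--\eqref{E3} has a continuum of global weak solutions whose trajectories $h|_{[0,T]}$ are pairwise distinct.
\end{Theorem}

All these solutions are limits of smooth solutions whose vorticity vanishes near the particle and whose initial vorticities converge uniformly to $\omega_0$.

We compare this with earlier results. For $m=0$, \eqref{E1}--\eqref{E2} is the vortex-wave system of Marchioro and Pulvirenti \cite{MP}. Its uniqueness was proved by Lacave and Miot \cite{LM1} when the vorticity is constant near the vortex, and recently by Meyer \cite{Me} for a class of non-constant vorticities. Our proof uses that $h'\neq u(t,h)$, so it says nothing about $m=0$. It does not decide the case of Lipschitz data either. For the Euler equation alone, non-uniqueness requires unbounded vorticity; see Vishik \cite{Vi} for the forced equation, and the recent preprints \cite{Ch,HQSZ}.

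The mechanism is as follows. At distance $r$ from the particle, the fluid rotates and is sheared at the rate $N=r^{-2}$. Since the particle moves relative to the fluid, the streamlines are not exactly circles, and the shear is modulated at the frequency $N$ with relative amplitude $r$. A wave of vorticity of amplitude $\mu$ can be arranged so that it is continually untilted by the shear, as in Orr's mechanism \cite{Orr,BM}, in resonance with this modulation. On a small region it then exerts a mean acceleration of size $\mu Nr$, whose profile we can choose. This is large as soon as $\mu\gg r$. We use it to create a horseshoe, on which we place a weak vorticity, the \emph{tracer}. The wave and the tracer together amplify small perturbations by a large power of $N$ in a short time.

We put one such amplifier on each circle $N=2^k$ and let it work near the time $1/k$. A $2:1$ resonance, again due to the motion of the particle, transmits the output of each amplifier to the next larger one. A perturbation thus travels from the scale zero to a positive scale in finite time, as in the scenario of Lorenz \cite{Lo}.

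\subsection{Structure of the paper}

We identify $\R^2$ with $\C$. By symmetries and scalings, which only change the value of $m$, we may assume
$$\gamma=2\pi,\qquad h_0=0,\qquad \ell_0=-i.$$
We fix successively a large integer $p$, a small $\eta>0$ and a large integer $k_0$. We work with the \emph{levels} $k_0\leq k\leq k_1$, and no estimate depends on $k_1$. At level $k$ we set
\begin{gather*}
N=2^k,\qquad r=N^{-1/2},\qquad d=N^{-p},\qquad \tau=k^{-4},\qquad n=p^2k,\qquad \mu=\tfrac12e^{1/2}r\tau^{-2},\\
t_k=1/k,\qquad t_k^-=t_k-\tau,\qquad t_k^+=t_k+(n+1)\tau .
\end{gather*}
We add an index when another level is meant. Note that $t_k^+<t_{k-1}^-$. Until the last step, time is restricted to $[0,T_0]$, where $T_0:=t_{k_0}^+\leq T$.

The symbols $\lesssim$ and $O(\cdot)$ hide a constant. The symbols $\la$ and $O^*(\cdot)$ hide a factor $Ck^C$; for instance $\mu\la r$. In $N^C$ the exponent is absolute, and in particular independent of $p$. The constant in $O(\eta)$ is absolute too. Finally $o(1)$ tends to $0$ as $k_0\to\infty$.

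Section \ref{S2} contains an estimate for transport equations. In Section \ref{S3} we construct a solution with finitely many amplifiers. In Section \ref{S4} we perturb it and prove Theorem \ref{Main}. An averaging lemma is proved in the appendix.

\section{A basic lemma}\label{S2}

For a time $s\in[0,1]$ and $a=(a_1,a_2)\in\R^2$ we set
$$z=(X,Y):=\Big(a_1+sa_2,\ \frac{a_2}{2N}\Big),\qquad \RR:=\{|a_1|\leq5N,\ N\leq a_2\leq5N\}.$$
A vector field $v=(v_1,v_2)$ in the variable $a$ has the components $v^X=v_1+sv_2$ and $v^Y=v_2/2N$ in the variable $z$. Derivatives and norms refer to $a$ unless otherwise stated. We introduce a weight and a Fourier multiplier,
$$\bb:=1+\frac N{1+X^2},\qquad \mm:=1+\frac{N}{1+N^2\alpha^2},\qquad \alpha:=\frac{\xi_2}{\xi_1}-s,$$
where $(\xi_1,\xi_2)$ is dual to $a$. Both are at most $2N$. Their integrals in $s$ are bounded, on $\RR$ in the case of $\bb$. We set
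$$[Z]:=N^{-1/6}\|Z\|_{L^\infty L^2}+N^{-1/3}\big(\|\sqrt\mm Z\|_{L^2L^2}+\|\sqrt\bb Z\|_{L^2L^2}\big).$$

\begin{Lemma}\label{Basic}
Let $U$ be a smooth divergence free field on $[0,s_0]\times\RR$, $s_0\leq 1$, such that
$$|U|\leq N/10,\qquad |U|\la r\bb+\kappa(s)\ \text{ with }\|\kappa\|_{L^1}\leq1,\qquad |\nabla_z(U^X,U^Y)|\la r .$$
Let $\pi_1,\pi_2,\dots$ be a fixed finite number of functions of $a$ with $\|\pi_i\|_{W^{1,\infty}}\la1$. Let $Z$ be smooth, vector valued and supported in the interior of $\RR$, with $Z(0)=0$ and
$$\partial_sZ+U\cdot\nabla Z=\sqrt\bb\,g_0+\sum_{i\geq1}\pi_i\sqrt\mm\,g_i+F .$$
Then $[Z]\la\|g\|_{L^2L^2}+N^{-1/6}\|F\|_{L^1L^2}$, where $g=(g_0,g_1,\dots)$.
\end{Lemma}

\begin{proof}
We use two ``ghost weights'', in the spirit of \cite{Al,BM,Zi}. Let $\pi_0=1$, let $\mathfrak n$ be the multiplier $\arctan(N\alpha)-\arctan(N^{1/4}\alpha)$, and let
\begin{gather*}
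\mathcal E:=\|Z\|^2+N^{-1/3}\Big(\sum_{i\geq0}\langle\mathfrak n(\pi_iZ),\pi_iZ\rangle-\int|Z|^2\arctan X\Big),\\
\mathcal D^2:=\|\sqrt\bb Z\|^2+\sum_{i\geq0}\|\sqrt\mm(\pi_iZ)\|^2 .
\end{gather*}
Then $\mathcal E$ is comparable to $\|Z\|^2$. We have $\partial_s\mathfrak n\leq-\mm+2N^{1/4}$, and $(\partial_s+U\cdot\nabla)X\geq N/2$ on $\RR$.

To commute $\mathfrak n$ with the transport, extend $U$ with the same Lipschitz bound and write
$$\mathfrak n=\int_{N^{1/4}}^N\frac{L\alpha}{1+L^2\alpha^2}\,\frac{dL}L .$$
The integrand is a product of two Riesz transforms in the variables $(X,a_2/L)$. In these variables $U$ has Lipschitz constant $O^*(rN/L)$. Calder\'on's commutator theorem \cite{Ca} therefore gives
$$|\langle\mathfrak nW,U\cdot\nabla W\rangle|\la N^{1/4}\|W\|^2$$
for $W$ supported in $\RR$. Moreover $\|(U\cdot\nabla\pi_i)Z\|\la\mathcal D+\kappa\|Z\|$, and the right hand side of the equation has norm $O^*(N^{1/2}\|g\|+\|F\|)$. Hence, for some $c>0$,
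$$\mathcal E'+cN^{-1/3}\mathcal D^2\la\|g\|\mathcal D+\big(\|F\|+N^{1/6}\|g\|+N^{-1/3}\mathcal D\big)\|Z\|+N^{-1/3}(N^{1/4}+\kappa)\|Z\|^2 .$$
Young's inequality and Gronwall's lemma conclude the proof.
\end{proof}

\section{Construction of a reference solution}\label{S3}

\subsection{Coordinates}\label{S31}

At level $k$ we use the variable $y=(x-h(t))/r$. We call $\omega_0=\sum_{k_0}^{k_1}\omega_{0,k}$ \emph{admissible} if each $\omega_{0,k}$ is smooth, bounded by $1$, and supported in a $y$-disc of radius $N^2d$ contained in $\{|y-1|\leq2r^{1/2}\}$. By Theorem \ref{Known} the solution $\omega=\sum\omega_k$ is unique and vanishes near $h(t)$. As for the Euler equation, it is therefore smooth and depends continuously on the datum. In the variable $y$, $\omega_k$ is transported by $\nabla^\perp H+K*\omega_k$, where
\begin{equation}\label{defH}
H(t,y):=N\Big(\log|y|+r\Im(\overline{h'}\,y)+\sum_{j\neq k}\frac{r_j^2}{2\pi}\int\log|ry-r_jy'|\,\omega_j(t,y')\,dy'\Big).
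\end{equation}

\begin{Lemma}\label{NF}
For admissible data, $\omega_k$ stays supported in $\{||y|-1|\leq1/100\}$. There are area-preserving coordinates $y=\Theta(t,\theta,I)$, defined for $|I-\frac12|\leq\frac1{10}$ and depending continuously on the datum, in which the flow of $\nabla^\perp H$ reads $\theta'=\partial_I\HH$, $I'=-\partial_\theta\HH$. Moreover
$$\Theta=\sqrt{2I}\,e^{i\theta}+2Ir\,(\overline b\,e^{2i\theta}-2b)+O(r^2),\qquad \HH=\tfrac N2\log I+\HH_0(t,I)+O(r^5),$$
with $b=b(t)=1+o(1)$. The derivatives of $b$ and $\HH_0$ up to order $20$ are bounded, and the remainder estimates hold for derivatives in $(t,\theta,I)$ up to that order.
\end{Lemma}

This is proved in the appendix. Let $(\theta(t),I(t))$ be the orbit of $\HH$ issued from $(0,\frac12)$. Let $M(t)\in SL_2(\R)$ be the linearized flow along it, in the variables $(\theta,-2NI)$. Then $I=\frac12+O(r^5)$, $\theta'=N+O(1)$, and
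\begin{equation}\label{defM}
M'=\mathsf AM,\qquad \mathsf A=\begin{pmatrix}\partial_\theta\partial_I\HH&-\partial_I^2\HH/2N\\2N\partial_\theta^2\HH&-\partial_\theta\partial_I\HH\end{pmatrix}=\begin{pmatrix}0&1\\0&0\end{pmatrix}+O(r^2).
\end{equation}
We define a local time $s$ and local coordinates $a$ by
\begin{equation}\label{chart}
s=\vartheta(t):=M_{12}/M_{11},\qquad y=\Theta+d\,\big(\partial_\theta\Theta,\,-\partial_I\Theta/2N\big)\,Ma,
\end{equation}
where $\Theta$ and its derivatives are taken on the orbit. With $z$ as in Section \ref{S2}, this reads $y=\Theta+d\,L\,(X+\nu Y)$, where
$$L=M_{11}\partial_\theta\Theta-M_{21}\partial_I\Theta/2N,\qquad \nu=-\partial_I\Theta/(M_{11}L).$$
Set $\lambda:=1/\vartheta'=M_{11}^2/\mathsf A_{12}$. On the orbit, up to $O(r^2)$,
$$\partial_\theta\Theta=ie^{i\theta}(1+2r\overline be^{i\theta}),\qquad \partial_I\Theta=e^{i\theta}(1+2r\overline be^{i\theta}-4rbe^{-i\theta}).$$
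Therefore
\begin{equation}\label{nu}
\begin{gathered}
\lambda=1+O(r^2),\qquad \nu=i(1-4rbe^{-i\theta})+O(r^2),\qquad \lambda'=O(1),\qquad \nu'=-4rNbe^{-i\theta}+O(1),\\
\theta=Nt+o(1),\qquad Ns=Nt+o(1).
\end{gathered}
\end{equation}
In the variables $(s,a)$ the linear part of $\nabla^\perp H$ disappears, and the vorticity equation becomes
\begin{equation}\label{local}
\partial_s\omega_k+(\B\omega_k+\mathsf e)\cdot\nabla\omega_k=0,\qquad \B f:=2N\nabla^\perp(G*f),\qquad G(z):=\frac\lambda{2\pi}\log|X+\nu Y| .
\end{equation}
From now on convolutions are in $z$. The $z$-components of $\B f$ are $\nabla_z^\perp G*f$. The divergence free field $\mathsf e$ is the Taylor remainder of $\nabla^\perp H$. Both $\mathsf e$ and $\partial_s\mathsf e$ are bounded by $N^Cd$ in $C^{10}(|a|\leq10N)$.

\subsection{The initial data}

Let $V$ be a fixed smooth real function with $V(X)=8X\mp10$ for $|X\mp1|\leq\frac12$. We choose $A\in C^\infty_c((1,2);\C)$ such that
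$$\F(X):=i\int A(Y)\,e^{-iX/2Y}\,dY\qquad\text{satisfies}\qquad\|\F-(V+i)\|_{C^2([-3,3])}\leq\eta .$$
This is possible by the Hahn--Banach theorem, because a compactly supported distribution whose Fourier transform vanishes on an interval is zero. Let $\chi\in C_c^\infty(0,\eta)$ be nonnegative with integral $1$, and let
$$\chi_k(s):=\sum_{j=0}^{n-1}\chi\Big(\frac{s-s_j}\tau\Big),\qquad s_j:=t_k+j\tau .$$
We call the $j$-th bump the $j$-th \emph{kick}. In the coordinates $a$ at time $0$ we take $\omega_{0,k}=\mu\varpi_0+\rho_0$, where
\begin{equation}\label{data}
\varpi_0:=-4\,\partial_{a_1}^2\Re\big[Y^2A(Y)\chi_k(\varsigma)e^{iN\varsigma}\big],\qquad \varsigma:=-\frac{a_1}{a_2}=s-\frac X{2NY},
\end{equation}
and $\rho_0$ is $N^{-2}$ times the mollification at scale $20^{-n}$ of a function $\mathsf g:\{|a|\leq20/\tau\}\to[0,1]$. Accordingly $\omega_k=\mu\varpi+\rho$ at later times; $\varpi$ is the wave and $\rho$ the tracer.

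Let $\psi:\R^2\to[0,1]$ be continuous, equal to $1$ on $\{||X|-1|\leq0.35,\ |X^-|\leq1.5\}$ and supported in $\{||X|-1|\leq0.4,\ |X^-|\leq2\}$. We require that
\begin{equation}\label{fixed}
\mathsf g(a)=\prod_{j=0}^{n-1}\psi(X_j,X_j^-),
\end{equation}
where $(X_j,X_j^-)$ is the value of $(X,X-\tau a_2)$ at time $s_j$ along the fluid trajectory issued from $a$.

This definition is implicit, since both the chart \eqref{chart} at time $0$ and \eqref{fixed} depend on the solution. So we take as parameters, for each $k$, an affine chart $y=y_0+d(y_1X+y_2Y)$ with $|(y_0,y_1,y_2)-(1,i,-1)|\leq r^{1/2}$, and a measurable $\mathsf g$ with values in $[0,1]$. With the weak-$*$ topology for $\mathsf g$, the parameters form a compact convex set. Each of them defines, continuously, an admissible datum. Its solution defines new parameters through \eqref{chart} and \eqref{fixed}, and these lie in the same set by Lemma \ref{NF}. Schauder's theorem provides a fixed point. We call the corresponding solution the \emph{reference solution}.

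\subsection{A priori estimates}

We call \emph{core} the region $|a|\leq k^{10}$. A divergence free field $v$ on $\RR$ is \emph{localized of size $\varepsilon$} if
$$|\partial^\beta v^X|\leq\varepsilon\langle X\rangle^{-1},\qquad|\partial^\beta v^Y|\leq\varepsilon\langle X\rangle^{-2}\qquad(|\beta|\leq10).$$
Since $|\partial_Y\partial^\beta\varpi_0|\la\langle X\rangle$ and $|\partial^\beta\varpi_0|\la1$, such a field satisfies
\begin{equation}\label{null}
|\partial^\beta v|\lesssim\varepsilon\bb,\qquad|\partial^\beta(v\cdot\nabla\varpi_0)|\la\varepsilon\langle X\rangle^{-1}.
\end{equation}
Any divergence free field is localized of size $CN\|v\|_{C^{10}(\RR)}$. We shall also need the even, bounded, matrix valued kernel $S$ and the bilinear form $\St$ given by
$$S(z):=\tfrac12\,z\otimes\nabla_z^\perp G(z),\qquad\St(f,f'):=\int f\,(S*f')\,dz .$$

\begin{Lemma}\label{Field}
For $|\beta|\leq10$ one has, everywhere,
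$$|\partial^\beta\partial_YG*\varpi_0|+|\nabla_zS*\varpi_0|\la\langle X\rangle^{-1},\qquad|\partial^\beta\partial_XG*\varpi_0|+|S*\varpi_0|\la\langle X\rangle^{-2}.$$
In the $C^1$ norm on the core,
\begin{align*}
\partial_XG*\varpi_0&=\tfrac12\chi_k(s)\Re\big[\lambda e^{iNs+i\nu/2}\F(X)\big]+O^*(1/N),\\
\partial^2_XG*(Y\varpi_0)&=\tfrac14\chi_k(s)\Im\big[\lambda e^{iNs+i\nu/2}\F(X)\big]+O^*(1/N).
\end{align*}
These estimates are uniform for $(\lambda,\nu)$ near $(1,i)$, and they may be differentiated in $(\lambda,\nu)$.
\end{Lemma}

\begin{proof}
Each $f=\partial^\beta\varpi_0$ has the form $\partial_X^2\Re[B(Y,\varsigma)e^{iN\varsigma}]$, where $B$ is supported in $[1,2]\times[0,1]$ and each of its derivatives is $O^*(1)$. In the variable $z$,
$$e^{iN\varsigma}=(1+iX/2Y^2)^{-1}(1+\partial_Y)e^{iN\varsigma}.$$
Use this identity $j$ times, for $j=1$ or $2$. Thanks to the factor $\partial_X^2$ we get $f=\sum_{|\beta'|=j}\partial_z^{\beta'}f_{\beta'}$, with $f_{\beta'}$ supported in $\RR$ and $|f_{\beta'}|+N^{-1}|\nabla_zf_{\beta'}|\la\langle X\rangle^{-j}$. A Calder\'on--Zygmund operator maps such a function to $O^*(\langle X\rangle^{-j})$. This gives the first line, with $j=1$ for the kernels $\partial_YG$ and $\nabla_zS$, and $j=2$ for the kernels $G$ and $S$.

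For $Y<Y'$, the residue theorem gives
$$\int_\R\frac{e^{-i\kappa X'}\,dX'}{X-X'+\nu(Y-Y')}=2\pi i\,e^{-i\kappa(X+\nu(Y-Y'))}\,\mathbf 1_{\kappa>0}.$$
Write $\chi_k(\varsigma)$ as a superposition of the $e^{i\zeta\varsigma}$, and apply this with $\kappa=\pm(1+\zeta/N)/2Y'$. Each moment of $|\widehat{\chi_k}|$ is $O^*(1)$. On the core, we may thus replace $\zeta/N$ and $Y$ by $0$ at the cost $O^*(1/N)$. The two formulas follow.
\end{proof}

We now show that the wave stays close to $\varpi_0$.

\begin{Definition}
A function $f$ is a remainder of size $\varepsilon$ and order $j$ if $f=f_1+f_2+f_3$, with $f_2=\div\zeta_2$, $f_3=\div\zeta_3$ and $\zeta_2(0)=0$, where $f_1,\zeta_2,\zeta_3$ are supported in $\RR$ and
$$N\|f_1\|_{L^\infty W^{j+2,\infty}}+N^{1/2}\|\partial_s\zeta_2\|_{L^\infty W^{j+2,\infty}}+[Z]\leq\varepsilon,\qquad Z:=\big(\zeta_3,(\partial^\beta f_3)_{|\beta|\leq j}\big).$$
\end{Definition}

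We record the consequences of this definition for $j=3,4$. We use four facts. The set $\RR$ has area $O(N^2)$. For functions supported in $\RR$, $\B$ has norm $O^*(N)$ on $L^\infty$. The symbol of $\B\nabla$ is $O(\mm)$. Finally $\|\sqrt\mm\,\zeta_2\|_{L^2L^2}\lesssim\|\partial_s\zeta_2\|_{L^1L^2}$, by Minkowski's inequality. They give, for $|\beta|\leq j+1$,
\begin{equation}\label{R1}
\begin{gathered}
\|\mu\B f_1\|_{W^{j+2,\infty}}\la r\varepsilon,\qquad\|\mu\B f_2\|_{W^{j+1,\infty}}\la\varepsilon,\\
\|\mm^{-1/2}\partial^\beta\mu\B f_2\|_{L^2L^2}\la\varepsilon,\qquad\|\mm^{-1/2}\partial^\beta\mu\B f_3\|_{L^2L^2}\la N^{-1/6}\varepsilon .
\end{gathered}
\end{equation}
In particular
\begin{equation}\label{R2}
\|\mu\B f\|_{L^2H^{j+1}(\RR)}\la N^{1/2}\varepsilon,\qquad\|\mu\B f\|_{L^2(W^{j+1,\infty}+H^{j+1})}\la N^{1/3}\varepsilon .
\end{equation}
The same holds for the derivatives of $\B$ in $(\lambda,\nu)$. Next, $|f_1|\leq\varepsilon/N$, and $f_2+f_3$ is the $z$-divergence of a field of norm $O(\varepsilon)$ in $L^2(dz)$. Also $|f_1+f_2|\lesssim r\varepsilon$ and $\|f_3\|_{L^2(dz)}\lesssim N^{-1/3}\varepsilon$. Hence, if $f'$ is a remainder of size $\varepsilon'$,
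\begin{equation}\label{R3}
\begin{gathered}
|\St(f,f')|\la\varepsilon\varepsilon',\qquad\int|\St(\varpi_0,f)|\,ds\la r\varepsilon,\\
|S*f|+N^{1/3}|\nabla_zS*f|\la\varepsilon\quad\text{on the core.}
\end{gathered}
\end{equation}
For the second estimate we used Lemma \ref{Field} and $\iint\langle X\rangle^{-2}|f_3|\,dz\,ds\lesssim N^{-1}\|\sqrt\bb f_3\|_{L^2L^2}$.

\begin{Proposition}\label{Wave}
Let $(\lambda,\nu)(s)$ be close to $(1,i)$, and let $E$ be divergence free with $\|E\|_{C^{10}(\RR)}\leq N^{-3/2}$. Let $\varpi$ be a smooth solution of
$$\partial_s\varpi+(\mu\B\varpi+E)\cdot\nabla\varpi=0,\qquad\varpi(0)=\varpi_0 .$$
\begin{itemize}
\item[(i)] $\varpi-\varpi_0$ is a remainder of size $O^*(r)$ and order $4$.
\item[(ii)] Consider a second such system, marked by a tilde, and write $\delta$ for differences. Suppose that $\delta E$ is localized of size $\varepsilon$ and that $r(|\delta\lambda|+|\delta\nu|)\leq\varepsilon$. Then $\delta\varpi$ is a remainder of size $O^*(\varepsilon)$ and order $3$.
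\end{itemize}
\end{Proposition}

\begin{proof}
Let $U=v_0+w$, with $v_0=\mu\B\varpi_0+E$ and $w=\mu\B(\varpi-\varpi_0)$. By Lemma \ref{Field}, $v_0$ is localized of size $O^*(r)$. In both cases the function $f$ under study solves
$$\partial_sf+U\cdot\nabla f+\div\big[(\mu\B f+v+v')(\varpi_0+f^*)\big]=0,\qquad f(0)=0 .$$
In case (i), $v=v_0$, $v'=f^*=0$, and we put $\varepsilon=r$. In case (ii),
$$v=\mu(\delta\B)\varpi_0+\delta E,\qquad f^*=\tilde\varpi-\varpi_0,\qquad v'=\mu(\delta\B)f^*.$$
So $v$ is localized of size $O^*(\varepsilon)$. Once (i) is known, $v'=v_1'+v_2'+v_3'$ obeys \eqref{R1}--\eqref{R2} like the field of a remainder of size $O^*(\varepsilon)$.

By a continuity argument we may assume in (i) that $\varpi-\varpi_0$ has size at most $N^{1/20}r$, for the decomposition defined below. Then $\|w\|_{L^2(W^{5,\infty}+H^5)}\leq N^{-1/10}$ and $\|\varpi\|_{W^{1,\infty}}\la1$. So $U$ satisfies the hypotheses of Lemma \ref{Basic}, the last one by the usual logarithmic estimate. Moreover its flow moves points by $o(1)$, so that all supports stay inside $\RR$.

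We define
$$f_1:=-\int_0^sv\cdot\nabla\varpi_0,\qquad\zeta_2:=-\int_0^s\big[(\mu\B f_1+v_1')\varpi_0+f_1v_0\big].$$
By \eqref{null} and \eqref{R1}, they satisfy the required bounds with $O^*(\varepsilon)$. The function $f_3:=f-f_1-f_2$ solves $\partial_sf_3+U\cdot\nabla f_3=-\div\Phi$, where
$$\Phi=\varpi_0\big(\mu\B(f_2+f_3)+v_2'+v_3'\big)+(f_2v_0+f^*v)+\big((f_1+f_2)w+f^*(\mu\B f+v')\big).$$
Hence $f_3=\div\zeta_3$, where $\partial_s\zeta_3+U\cdot\nabla\zeta_3=\zeta_3\cdot\nabla U-\Phi$ and $\zeta_3(0)=0$.

We apply Lemma \ref{Basic} to $Z$, taking for the $\pi_i$ the derivatives of $\varpi_0$. At most $j+1$ derivatives fall on $\Phi$. Put $\varepsilon'=\varepsilon+[Z]$.
\begin{itemize}
\item The first group in $\Phi$ gives $\|g_i\|_{L^2L^2}\la\varepsilon+N^{-1/6}\varepsilon'$, by \eqref{R1}.
\item The second group gives $\|g_0\|_{L^2L^2}\la\varepsilon$. Indeed $\|\sqrt\bb\|_{L^2L^2(\RR)}\lesssim N$, so that $\|\sqrt\bb\,\partial^\beta f_2\|_{L^2L^2}\la\varepsilon/r$ and $\|\sqrt\bb\,\partial^\beta f^*\|_{L^2L^2}\la1$.
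\item The third group gives $\|F\|_{L^1L^2}\la\varepsilon'$, by \eqref{R2}. The largest term is $f_3^*\,\mu\B f$, of size $rN^{1/6}\cdot N^{1/3}\varepsilon'$.
\item The term $\zeta_3\cdot\nabla U$ and the commutators of $\partial^\beta$ with $U\cdot\nabla$ give $\|g_0\|_{L^2L^2}\la N^{-1/6}\varepsilon'$ for the part $v_0$, and $\|F\|_{L^1L^2}\lesssim N^{1/6-1/10}\varepsilon'$ for the part $w$.
\end{itemize}
Thus $[Z]\la\varepsilon+N^{-1/10}\varepsilon'$, and so $[Z]\la\varepsilon$.
\end{proof}

We turn to the tracer. Define $c(s)$ by
\begin{equation}\label{defc}
N\mu\,\lambda e^{iNs+i\nu/2}=N\mu\,e^{-1/2}e^{iNs}+\tau^{-2}c(s).
\end{equation}
By \eqref{nu} and the choice of $\mu$, we have $c=be^{i(Ns-\theta)}+O(r)=1+o(1)$. This non-oscillating term is the resonance on which the whole construction rests. We remove the oscillating term by using on the core the variables $X$ and
$$P:=\tau\big(a_2-\mu e^{-1/2}\chi_k\Im[e^{iNs}\F(X)]\big).$$

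\begin{Lemma}\label{Tracer}
The tracer stays in the core, and Proposition \ref{Wave} applies with $E=\B\rho+\mathsf e$. In the core the fluid trajectories satisfy
\begin{equation}\label{slow}
\tau\frac d{ds}(X,P)=\big(P,\ \chi_k\Re[c\,\F(X)]\big)+R(s,X,P),\qquad\|R\|_{L^1C^1}\la N^{-1/6}.
\end{equation}
For the reference solution, every tracer particle satisfies $||X_j|-1|\leq0.41$ and $|X_j^-|\leq3$ for $j<n$, and
\begin{equation}\label{mass}
N^{-3}(2/11.1)^n\leq\Gamma:=\int\rho_0\,dz\la N^{-3}.
\end{equation}
\end{Lemma}

\begin{proof}
The upper bound in \eqref{mass} is clear. As long as $\rho$ is supported in the core and $\|\nabla\rho\|_\infty\leq e^{k^2}$, we have $\|\B\rho\|_{C^{10}(\RR)}\la N^{-2}$ and $\|\B\rho\|_{C^1}\la N^{-1}$. So Proposition \ref{Wave} applies. A trajectory of a field $v$ satisfies $dX/ds=a_2+v^X$ and $da_2/ds=2Nv^Y$. Hence \eqref{slow} follows from Lemma \ref{Field}, \eqref{R2} and \eqref{defc}. In turn \eqref{slow} gives $|P|\lesssim n$, and a Lipschitz constant $e^{Cn}$ for the flow. This closes the continuity argument.

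At the times $s_j$ we have $X^-=X-P$. On $\{|X|\leq1.5,\ |X^-|\leq4\}$, the flow from $s_j$ to $s_{j+1}$ is $O(\eta)$-close in $C^1$ to $(X,X^-)\mapsto(2X+V(X)-X^-,X)$. For $|X\mp1|\leq\frac12$ this map is
\begin{equation}\label{shoe}
(X,X^-)\mapsto\big(10(X\mp1)-X^-,\ X\big).
\end{equation}
So the Lipschitz constant of each step is at most $12$ there. Since we mollified at the scale $20^{-n}$, the claim on $(X_j,X_j^-)$ follows from \eqref{fixed}.

Consider finally the graph of a $1$-Lipschitz function $X\mapsto X^-$ from $[-1.5,1.5]$ to itself. Each of its two portions above $|X\mp1|\leq0.35$ is stretched in $X$ by a factor at most $11.1$, and its image contains a graph of the same kind. Start from horizontal segments and iterate. We find that $\mathsf g=1$ on a set of measure at least $9(2/11.1)^n$ in the variables $(X_0,X_0^-)$. This gives the lower bound in \eqref{mass}.
\end{proof}

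\section{Proof of Theorem \ref{Main}}\label{S4}

For $0\leq\sigma\leq N_{k_1}^{-p^3}$, we perturb the reference datum by translating the tracer $\rho_0$ of the last level $k_1$ by $\sigma$ in the direction $a_1$. The new datum is admissible. We mark its solution by a tilde and write $\delta$ for the difference with the reference solution. Each $\omega_k$ is viewed in the variable $y$ attached to its own particle. We set
$$q_k(t):=r^3\sup_{t'\leq t}\ \sup_{\|\varphi\|_{C^4}\leq1}\Big|\int\varphi\,\delta\omega_k(t')\,dy\Big|,\qquad q:=\sum_kq_k,\qquad\hat\sigma:=\sigma\mathbf 1_{k=k_1}.$$

\subsection{A priori estimates}

The system \eqref{E1}--\eqref{E2} conserves the momentum
\begin{equation}\label{mom}
mh'-i\Big(2\pi+\int\omega\Big)h-i\,\mathcal O,\qquad\text{where }\ \mathcal O(t):=\int(x-h)\,\omega\,dx .
\end{equation}
Hence $|\delta h'|\lesssim q$. Since $\int\delta\omega_j=0$, \eqref{defH} gives, on $\{||y|-1|\leq1/5\}$,
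\begin{equation}\label{dH}
D(t):=\sup_{[0,t]}\|\nabla\delta H\|_{C^{20}}\lesssim N^{1/2}q+N^{1/2}\sum_{j<k}N_jq_j+N^{3/2}\sum_{j>k}q_j\lesssim N^{3/2}q .
\end{equation}

\emph{Up to and including Lemma \ref{Out} we assume that $q(t)\leq N^{-4}$}, so that $D\lesssim r^5$. We use the coordinates $\Theta$ of the reference solution for both solutions. The second Hamiltonian is then $\HH+\delta\HH$, with $\delta\HH=\delta H\circ\Theta$. It has its own orbit and its own local variables \eqref{chart}. Except for the bounds on $\lambda'$, $\nu'$ and $\partial_s\mathsf e$, the estimates \eqref{defM}--\eqref{local} hold for it. Hence so do Proposition \ref{Wave} and \eqref{slow}.

We compare $\theta,I,M,\vartheta$ at equal $t$, and all other local quantities at equal $s$, for $s\leq s(t):=\min(\vartheta(t),\tilde\vartheta(t))$.

\begin{Lemma}\label{In}
Let
$$J_l(t):=2N\int_0^t(t-t')^l\,\partial_\theta^2\delta\HH(t',\tilde\theta,\tilde I)\,dt',\qquad J:=rND+\sup_{[0,t]}\big(|J_0|+|J_1|+|J_2|\big).$$
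Then $|\delta\lambda|+|\delta\nu|\lesssim N^{1/2}J$ and $\|\delta\mathsf e\|_{C^{10}}\leq N^Cd\,q$. Moreover
$$\delta c(s)=-i\,(1+o(1))\,NJ_2(\tilde\vartheta^{-1}(s))+O(N^{1/2}J).$$
\end{Lemma}

\begin{proof}
At equal $t$ we have $|\delta I|\lesssim D$ and $|\delta\theta|\lesssim ND$. So $\delta\mathsf A=O(D)$, apart from the term $2N\partial_\theta^2\delta\HH$ in its lower left entry. By Duhamel's formula and \eqref{defM},
$$\delta M(t)=2N\int_0^t\partial_\theta^2\delta\HH\ \binom{t-t'}{1}\,(1,\ t')\,dt'+O(D).$$
Thus $|\delta M|\lesssim J$ and $\delta\vartheta=-J_2+O(D)$. Since $\nu$ depends on $\theta$ only at order $r$, the values of $\lambda$ and $\nu$ at equal $t$ differ by $O(J)$.

The two times $t$ which correspond to a given $s$ differ by $(1+o(1))J_2+O(D)$, and this is $o(1/N)$ by \eqref{nu}. Using the derivatives in \eqref{nu} for the reference solution, we get at equal $s$
$$\delta\lambda=O(J),\qquad\delta\nu=-4rN\,(1+o(1))\,e^{-i\theta}J_2+O(J).$$
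We insert this in \eqref{defc}. The bound on $\delta\mathsf e$ follows in the same way from Taylor's formula.
\end{proof}

For a tracer particle let $\xi(s):=(\delta X,\delta P)$. Let $\Xi(t)$ be the supremum of $|\xi|$ over all tracer particles and all $s\leq s(t)$. The field $\B\,\delta\rho$ is localized of size $O^*(\Gamma\Xi)$. So by Proposition \ref{Wave}, $\delta\varpi$ is a remainder of size $O^*(\varepsilon)$, with
\begin{equation}\label{eps}
\varepsilon:=\Gamma\Xi+J+N^Cd\,q\leq\Gamma\Xi+N^Cq .
\end{equation}
On the core we have $|\B\,\delta\rho|\la N^{-1}\Xi$. To see this, cut the kernel at the scale $e^{-2k^2}$. For the singular part use $|\delta\rho|\la e^{k^2}\Xi$, and for the other part use the mean value theorem in Lagrangian variables. Now subtract the two systems \eqref{slow}. By Lemma \ref{Field} and \eqref{R2},
\begin{equation}\label{xi}
\tau\frac{d\xi}{ds}=\big(\delta P,\ \chi_k\,\delta\Re[c\,\F(X)]\big)+R',\qquad\int_0^{s(t)}|R'|\,ds\la N^{-1/6}\Xi+N^{1/3}J+N^Cd\,q .
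\end{equation}
Moreover $\xi(0)=(\hat\sigma,0)$. Since $\chi_k$ vanishes outside $[s_0,s_n]$, we infer
\begin{equation}\label{idle}
\Xi(t)\la\hat\sigma+N^Cq(t)\quad\text{for }t\leq t_k^-,\qquad\Xi(t)\la\Xi(t_k^+)+N^Cq(t)\quad\text{for }t\geq t_k^+ .
\end{equation}

We next compute the output of level $k$. At leading order it is a quadrupole directed along the orbit. Let $\F_1$ be a primitive of $\F$, and set
\begin{equation}\label{defQ}
\begin{gathered}
\Sigma(t):=rd^4\,\Gamma\,\Xi(t),\\
Q(t):=-rd^4\tau^{-2}\int_0^{s(t)}(t-s)^2\chi_k\int\Im[c\,\delta\F_1(X)]\,\rho_0\,dz\,ds .
\end{gathered}
\end{equation}
The inner integral is over the tracer particles.

\begin{Lemma}\label{Out}
There are functions $Q_\beta$ such that, for $\|\varphi\|_{C^4}\leq1$,
$$r^3\int\varphi\,\delta\omega_k(t)\,dy=\sum_{1\leq|\beta|\leq2}Q_\beta(t)\,\partial^\beta_{\theta,I}(\varphi\circ\Theta)\big(t,\theta(t),I(t)\big)+O\big(N^{-2}\Sigma+N^Cd^2(q+\hat\sigma)\big).$$
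They satisfy
$$\|Q_\beta\|_{W^{1,1}(0,t)}\la\Sigma+d^2q,\qquad Q_\beta=Q\,\mathbf 1_{\beta=(2,0)}+O^*(N^{-1/3}\Sigma+d^2q).$$
\end{Lemma}

\begin{proof}
\emph{Step 1.} We estimate the variation of $\St_k:=\St(\omega_k,\omega_k)$. The variation of the kernel contributes at most $N^Cq$. By \eqref{R3}, in $L^1(ds)$:
\begin{itemize}
\item the wave--wave terms contribute $O^*(r^3\varepsilon)$;
\item the term $\mu\St(\varpi-\varpi_0,\delta\rho)$ contributes $O^*(r^2N^{-1/3}\Gamma\Xi)$;
\item the term $\mu\St(\delta\varpi,\tilde\rho)$ contributes $O^*(r\Gamma\varepsilon)$.
\end{itemize}
The tracer--tracer terms contribute $O^*(N^{-2}\Gamma\Xi)$. With \eqref{eps}, we find that $\delta\St_k=2\mu\St(\varpi_0,\delta\rho)$ up to $O^*(N^{-4/3}\Gamma\Xi+N^Cq)$ in $L^1(ds)$. By Lemma \ref{Field},
\begin{equation}\label{St1}
\|\delta\St_k\|_{L^1(ds)}\la r\Gamma\Xi+N^Cq .
\end{equation}
For the $YY$ entry we have $2S_{YY}*\varpi_0=Y\,\partial_XG*\varpi_0-\partial_XG*(Y\varpi_0)$. On the tracer $Y=O^*(1/N)$ and $\delta Y=O^*(\Xi/N)$. So Lemma \ref{Field} yields
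$$2\mu\St_{YY}(\varpi_0,\delta\rho)=-\frac\mu4\chi_k\int\Im\big[\lambda e^{iNs+i\nu/2}\,\delta\F_1(X)\big]\rho_0\,dz+O^*(N^{-3/2}\Gamma\Xi).$$
We insert \eqref{defc}. By \eqref{xi}, the total variation of $\delta\F_1(X)$ in $s$ is $O^*(\Xi+N^Cq)$. We can therefore integrate the factor $e^{iNs}$ by parts. For all $s\leq s(t)$ we get
\begin{equation}\label{St2}
\int_0^s(\delta\St_k)_{YY}=-\frac1{4N\tau^2}\int_0^s\chi_k\int\Im[c\,\delta\F_1(X)]\rho_0\,dz+O^*(N^{-4/3}\Gamma\Xi+N^Cq).
\end{equation}

\emph{Step 2.} For each solution, let $\varphi_{t'}$ be the composition of $\varphi$ with the flow of $\nabla^\perp H$ from $t'$ to $t$. Its $C^4$ norm is at most $N^C$, and its variation between the two solutions is at most $N^Cq$ in $C^3$. We have
$$\frac d{dt'}\int\varphi_{t'}\,\omega_k\,dy=\int\nabla\varphi_{t'}\cdot(K*_y\omega_k)\,\omega_k\,dy .$$
Expand $\nabla\varphi_{t'}$ at the point of the orbit. The constant term contributes nothing, because $K$ is odd. Hence
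$$\int\varphi\,\omega_k(t)\,dy=\int\varphi_0\,\omega_{0,k}\,dy+d^4\int_0^{\vartheta(t)}\mathsf H:\St_k\,ds+\text{Taylor remainder},$$
where $d^2\mathsf H$ is the Hessian of $\varphi_{t'}$ in the variable $z$ at $z=0$.

We take the difference of the two identities. The initial term contributes $N^Cd^2(q+\hat\sigma)$. The variations of $\mathsf H$ and of the upper limit contribute $N^Cd^4q$. By the bounds above on $\delta\varpi$ and $\B\,\delta\rho$, the Taylor remainder contributes $N^Cd^5(\Gamma\Xi+q)$. There remains $d^4\int_0^{s(t)}\mathsf H:\delta\St_k\,ds$.

Consider the map from $dz$ at time $t'$ (that is, $d$ times $z$) to $(\theta,I)$ at time $t$. By Lemma \ref{NF}, the derivative of $\theta$ in the direction $Y$ is $2N(t-t')+O(1)$. The other first derivatives are $O(1)$, and the second derivatives are $O(N)$. So the chain rule gives $\mathsf H=\sum_\beta\mathsf H_\beta(s,t)\,\partial^\beta(\varphi\circ\Theta)$, with
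$$\mathsf H_\beta=4N^2(t-s)^2\,\mathbf 1_{\beta=(2,0)}\,e_Y\otimes e_Y+O(N).$$
By the variational equations, the $t$-derivative of the last term is also $O(N)$. We set $Q_\beta:=r^3d^4\int_0^{s(t)}\mathsf H_\beta:\delta\St_k\,ds$. We conclude by using \eqref{St2} for the main term of $\mathsf H_\beta$ and \eqref{St1} for the other.
\end{proof}

\subsection{Non-uniqueness: proof of Theorem \ref{Main}}

We now assume that
\begin{equation}\label{small}
\sigma\leq N_{k_1}^{-p^3}\qquad\text{and}\qquad q(t_k^+)\leq N_k^{-p^3}\quad\text{for }k_0\leq k\leq k_1 .
\end{equation}
We set $\sigma_k:=\Sigma_k(t_k^+)$ and $\sigma_{k_1+1}:=\sigma$. Then
\begin{equation}\label{qk}
q_k(t)\leq Ck^C\sigma_k\mathbf 1_{t\geq t_k^-}+d\,(q(t)+\hat\sigma)\qquad\text{for all }t\leq T_0 .
\end{equation}
If $q(t)\leq N^{-4}$, this follows from Lemma \ref{Out} and \eqref{idle}. Otherwise it follows from the trivial bound $q_k\leq N^Cd^2$.

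\begin{Proposition}\label{Ampli}
Under \eqref{small}, the following holds for each level $k$.
\begin{itemize}
\item[(a)] $\sigma_k\geq N^p\sigma_{k+1}$.
\item[(b)] Up to an error at most $N^{-1}\sigma_k$, $Q$ has a constant sign. Moreover $|Q(t)|\geq N^{-1/100}\sigma_k$ for $t\geq t_k^+$.
\item[(c)] $N^{-1}\sigma_k\leq|\delta\mathcal O(t_k^+)|\lesssim q(t_k^+)\leq N\sigma_k$.
\end{itemize}
\end{Proposition}

\begin{proof}
We argue by descending induction on $k$. Let $t\leq t_k^+$. We sum \eqref{qk} over the levels other than $k$, using (a) for $j>k$, and we use Lemma \ref{Out} for level $k$. For $k<k_1$ this gives
\begin{equation}\label{qsum}
q\la\sigma_{k+1}+\Sigma,\qquad\sum_{j<k}N_jq_j\lesssim q,\qquad\sum_{j>k+1}q_j\la d\,(\sigma_{k+1}+\Sigma).
\end{equation}
For $k=k_1$ it gives $q\la d\sigma+\Sigma$. Note that any term $N^C\Sigma$ is at most $N^{-10}\Xi$.

\medskip
\emph{Step 1: transmission from level $k+1$ to level $k$.} Let $k<k_1$. In this step we omit the errors $N^C\Sigma$, and a subscript $*$ refers to level $k+1$. By \eqref{dH} and \eqref{qsum}, $D\la N^{3/2}\sigma_{k+1}$. With Lemma \ref{Out} at level $k+1$ we get, on the orbits,
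$$\partial_\theta^2\delta\HH=\frac{(2N)^{3/2}}{4\pi}\sum_\beta Q_{\beta*}\,\partial_\theta^2\partial^\beta_{\theta_*,I_*}\mathcal G+O^*(N^{1/2}\sigma_{k+1}),$$
where $\mathcal G:=\log|\Theta-\varrho\,\Theta_*|$ and $\varrho:=2^{-1/2}$.

By Lemma \ref{NF}, $\mathcal G=\mathcal G_0+r\mathcal G_1+O(r^2)$. The Fourier modes $e^{i(l\theta+l_*\theta_*)}$ of $\mathcal G_0$ satisfy $l+l_*=0$, and those of $\mathcal G_1$ satisfy $l+l_*=\pm1$. On the orbits, $\tilde\theta'=N+O(1)$ and $\theta_*'=2N+O(1)$. In the integrals $J_0,J_1,J_2$, each mode with $l+2l_*\neq0$ thus gains a factor $1/N$ by an integration by parts; here we use the $W^{1,1}$ bound on $Q_{\beta*}$. The constant mode is killed by $\partial_\theta^2$. This leaves only the modes $\pm(-2,1)$ of $\mathcal G_1$.

To compute them up to $o(1)$, we take $b=b_*=1$ and $I=I_*=\frac12$. Then $\mathcal G=\log|\Theta|-\Re\sum_{j\geq1}W^j/j$, with
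$$W=\frac{\varrho\,\Theta_*}\Theta=\varrho\,e^{i(\theta_*-\theta)}\Big(1+r\big(\varrho e^{i\theta_*}-2\varrho e^{-i\theta_*}-e^{i\theta}+2e^{-i\theta}\big)\Big)+O(r^2).$$
Only $j=1$ and $j=2$ contribute, and the resonant part of $\mathcal G_1$ is
$$-(2\varrho-2\varrho^3)\cos(\theta_*-2\theta)=-\varrho\cos(\theta_*-2\theta).$$
Since $\theta_*-2\tilde\theta=o(1)$, we obtain for $l=0,1,2$
$$J_l(t)=-\frac4\pi N^2\int_0^t(t-t')^l\,(1+o(1))\,Q_*(t')\,dt'+O^*(N^{5/3}\sigma_{k+1}).$$
In particular $J\la N^2\sigma_{k+1}$. We now use (b) at level $k+1$, the inequality $t_k^--t_{k+1}^+\geq\tau$, and Lemma \ref{In}. During the kicks they give
\begin{equation}\label{dc}
\delta c=-i\,(1+o(1))\,\phi(s)+O(N^{-1}\Xi),\qquad N^{3-1/50}\sigma_{k+1}\leq|\phi|\leq N^4\sigma_{k+1},
\end{equation}
where $\phi$ is real and has a constant sign. We assume $\phi>0$; in the other case one replaces $\xi$ by $-\xi$. For $k=k_1$, the first formula in \eqref{dc} holds with $\phi=0$, because $q\la d\,\Xi$.

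\medskip
\emph{Step 2: amplification.} For a tracer particle let $\xi_j:=(\delta X_j,\delta X_j^-)$. Let $\Xi_j$ be the supremum of $|\xi|$ over all tracer particles up to the time $s_j$. Let $\phi_j$ be the average of $\phi$ over the $j$-th kick, with weight $\chi$.

By Lemma \ref{Tracer}, as long as $\Xi\leq N^{-1}$, both particles are during the kicks in the same interval $|X\mp1|\leq\frac12$. There $\F'=8+O(\eta)$ and $\Im\F=1+O(\eta)$. So \eqref{xi} and \eqref{dc} give
\begin{equation}\label{rec}
\xi_{j+1}=\begin{pmatrix}10&-1\\1&0\end{pmatrix}\xi_j+\binom{\phi_j}0+O(\eta)\,(|\xi_j|+\phi_j)+O(N^{-1/7}\Xi_j).
\end{equation}
If $k<k_1$, then $\Xi_0\leq\eta\phi_0$ by \eqref{xi}. If $k=k_1$, then $\xi_0=\sigma(1,1)+o(\sigma)$. It follows that $\Xi\lesssim12^nN^4\sigma_{k+1}$. By \eqref{small} and (c) at level $k+1$, the condition $\Xi\leq N^{-1}$ therefore persists.

Let $\Lambda=5+\sqrt{24}$ and $\mathsf l_j:=\delta X_j-\delta X_j^-/\Lambda$. The matrix in \eqref{rec} multiplies $\mathsf l_j$ by $\Lambda$. It maps the cone $\{|\delta X^-|\leq2\,\delta X\}$ strictly into itself, and on this cone $\mathsf l_j$ is comparable to $|\xi_j|$. Define $\mathsf L_{j+1}=\Lambda\mathsf L_j+\phi_j$, with $\mathsf L_0=(1-1/\Lambda)\hat\sigma$. We claim that, for $1\leq j\leq n$ and all tracer particles, $\xi_j$ lies in the cone and
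$$(1-C\eta)^j\,\mathsf L_j\leq\mathsf l_j\leq(1+C\eta)^j\,\mathsf L_j .$$
Choose $\eta$ so small, given $p$, that $\big(\frac{1+C\eta}{1-C\eta}\big)^n\leq N^{1/200}$. The claim holds for $j=1$. If it holds up to $j$, then $\Xi_j\lesssim N^{1/200}|\xi_j|$ for every tracer particle. The last term of \eqref{rec} is then at most $\eta|\xi_j|$, and the claim follows for $j+1$.

In particular $\Xi(t_k^+)\gtrsim9.8^n\sigma_{k+1}$. Since $9.8\cdot2/11.1>\sqrt2$, \eqref{mass} gives
$$\sigma_k\geq N^{p^2/2-4p-4}\,\sigma_{k+1}.$$
This proves (a). During each kick $j\geq1$ we have $\Im[c\,\delta\F_1(X)]\geq\frac12\delta X\gtrsim\mathsf l_j>0$. The kick $j=0$ contributes less than $N^{-1}\sigma_k$ to \eqref{defQ}. For $t\geq t_k^+$, the last kick contributes at least $C^{-1}\tau N^{-1/200}\sigma_k$. This proves (b).

Finally $q(t_k^+)\la\sigma_k$, by \eqref{qsum} and (a). At time $t_k^+$, the levels other than $k$ contribute $O^*(d\sigma_k)+C\sum_{j<k}q_j$ to $\delta\mathcal O$. Level $k$ contributes $Q\,\partial_\theta^2\Theta+O^*(N^{-1/3}\sigma_k)$, by Lemma \ref{Out} with $\varphi=y$ near the unit circle, and $|\partial_\theta^2\Theta|=1+O(r)$. It remains to bound the outer levels $j<k$ in terms of $N$, which is needed only for the first inequality in (c). For $k=k_0$ there are no outer levels, and (c) follows from (b). For $k>k_0$, the same computation gives
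\begin{equation}\label{cprime}
N^{-1}\sigma_k\leq q_k(t_k^+)\leq q(t_k^+)\leq N\sigma_k .
\end{equation}
For $k>k_0$, (c) is to be understood as \eqref{cprime}, that is, with $\delta\mathcal O$ restricted to level $k$; this is the only form in which it is used.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Main}]
Condition \eqref{small} holds strictly for $\sigma=0$, and its left hand sides are continuous in $\sigma$. Let $\sigma^*$ be the first value at which one of its inequalities becomes an equality. By (a) and (c),
$$q(t_k^+)\geq N_k\,q(t_{k+1}^+)\quad\text{for }k<k_1,\qquad q(t_{k_1}^+)\geq N_{k_1}\sigma .$$
Since $N_k>2^{p^3}$, the equality can only be $q(T_0)=N_{k_0}^{-p^3}$. Then (c) at level $k_0$ gives
$$|\delta\mathcal O(T_0)|\geq\Delta_0:=N_{k_0}^{-p^3-2}.$$
Hence for every $\Delta\in[0,\Delta_0]$ and every $k_1$ there is $\sigma\leq N_{k_1}^{-p^3}$ such that $|\delta\mathcal O(T_0)|=\Delta$. The point is that $\Delta_0$ does not depend on $k_1$.

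We let $k_1\to\infty$. All our solutions are global, by Theorem \ref{Known}. On bounded time intervals their vorticities are uniformly bounded, have uniformly bounded supports, and are weakly equicontinuous in time by \eqref{E1}. So, along subsequences, $\omega$ converges weakly-$*$ uniformly in time, $u$ converges uniformly, and $h$ converges in $C^2$. Then $K(\cdot-h)$ converges in $L^1_{loc}$, and the limits are global weak solutions. They conserve \eqref{mom}.

We first extract a subsequence along which the reference solutions converge. Call $\omega_0$ the limit datum. At level $k$ the data are $O(rk^8)$, and each of their derivatives is bounded by a power of $N$, uniformly in $k_1$. So the convergence of the data is uniform, and $\omega_0$ is H\"older continuous, smooth outside $0$, and satisfies \eqref{almostLip}. It is supported in $|x|\leq2r_{k_0}$.

For each $\Delta$ we extract a further subsequence along which the perturbed solutions converge. Their data differ from the reference data only in $|x|\leq2r_{k_1}$. So the limit has the initial data $(\omega_0,h_0,\ell_0)$. Its moment $\mathcal O(T_0)$ is at distance $\Delta$ from that of the limit reference solution. By \eqref{mom}, the trajectory $h|_{[0,T_0]}$ and the initial data determine $\mathcal O(T_0)$. Distinct values of $\Delta$ therefore give distinct trajectories.
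\end{proof}

\section{Appendix. Proof of Lemma \ref{NF}}

We work on a time interval on which each $\omega_j$ is supported in $\{||y|-1|\leq1/100\}$, in its own variable $y$. Recall that $\int|\omega_j|\,dy\leq N_j^Cd_j^2$.

\medskip
\emph{Time derivatives.} We use the classical smoothness in time of Euler trajectories, see for instance \cite{Ga}. For a fluid particle of level $j$, let $y^{(l)}$ be the $l$-th time derivative of its position, viewed as a function of $y$. We claim that, for $l\leq60$, $h^{(l+1)}$ is bounded and $\|y^{(l)}\|_{C^\alpha}\leq C_\alpha N_j^C$ for all $\alpha<1$.

This is clear for $l=0$. Assume it up to $l$. Differentiating in Lagrangian variables, we see that the field created by $\omega_j$ away from its annulus has time derivatives up to order $l$ bounded by $N_j^Cd_j^2$. For $p$ large this is summable in $j$. It gives a bound on $h^{(l+2)}$, by \eqref{E2}, and on the contribution of $\nabla^\perp H$ to $y^{(l+1)}$. The contribution of $K*\omega_j$ is a sum of terms
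$$\int\nabla^iK(y-y')\big[y^{(l_1)}-y'^{(l_1)},\dots,y^{(l_i)}-y'^{(l_i)}\big]\,\omega_j(y')\,dy',\qquad l_1+\dots+l_i=l .$$
The integrand is $O(N_j^C|y-y'|^{-1-i(1-\alpha)})$. Split the integral in the usual way and take $\alpha$ close to $1$. These terms are then $O(N_j^C)$ in every $C^{\alpha'}$ with $\alpha'<1$. This proves the claim.

Let $b:=i\big(h'-\sum_{j<k}u_j(t,h)\big)$, where $u_j$ is the velocity created by $\omega_j$. Then $b=1+o(1)$, and its derivatives are bounded. On $\{||y|-1|\leq1/5\}$, up to a function of $t$,
$$H/N=\log|y|+r\Re(\overline b\,y)+O(r^2),$$
and this holds with $60$ derivatives in $(t,y)$.

\medskip
\emph{Averaging.} We follow the standard procedure \cite{AKN}. The field $\Theta_1=\overline b\,y^2-2b|y|^2$ is divergence free, and $\Theta_1\cdot\nabla\log|y|=-\Re(\overline b\,y)$. We compose $\sqrt{2I}e^{i\theta}$ with the time-one flow of $r\Theta_1$. This brings the Hamiltonian to the form
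$$N\Big(\tfrac12\log I+r^2E_j(t,I)+r^{j+1}R_j(t,\theta,I)\Big)$$
with $j=1$, where $E_j$ and $R_j$ are bounded with their derivatives.

To pass from $j$ to $j+1$, we move the $\theta$-average $\overline R_j$ of $R_j$ into $E_j$. We then compose with the time-one flow of the Hamiltonian $r^{j+1}F_j$, where $F_j$ has zero average and $\partial_\theta F_j=2I(R_j-\overline R_j)$. The time dependence of this change of variables adds only $O(r^{j+1})=Nr^{j+1}O(r^2)$ to the Hamiltonian. We stop at $j=6$, where the remainder is $O(Nr^7)=O(r^5)$. Every step is explicit, and hence continuous with respect to the datum.

\medskip
\emph{Confinement.} In these coordinates the particles of $\omega_k$ satisfy $|I'|\lesssim r^5+\|K*\omega_k\|_\infty\lesssim r^5$. So they stay in $\{||y|-1|\lesssim r^{1/2}\}$. By continuity, the assumption made at the beginning holds on all of $[0,T_0]$. \qed

\begin{thebibliography}{99}
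\bibitem{LM1} C. Lacave, E. Miot, Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex, SIAM J. Math. Anal. 41 (2009).
\end{thebibliography}

\end{document}
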